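\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
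\numberwithin{equation}{section}

\begin{document}

\title[Rotation domains and Herman rings along the unit circle]
{Exotic rotation domains and Herman rings for quadratic H\'enon maps
along the whole unit circle of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krikorian proved, with the help of a computer, that quadratic H\'enon maps can have exotic
rotation domains and attracting Herman rings. His examples have certain Jacobians close to
$e^{2\pi i/3}$. We show that both phenomena occur all along the unit circle. For every Brjuno
number $\beta$ there is a positive measure set of reversible quadratic H\'enon maps with Jacobian
$e^{2\pi i\beta}$ having an exotic rotation domain. There is $\e_0>0$ such that every $b\in\C$
with $1-\e_0<|b|<1$ is the Jacobian of quadratic H\'enon maps with an attracting Herman ring.
When $b$ is real and positive these maps can be chosen real. No computer is used.
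\end{abstract}

\maketitle
\tableofcontents

\section{H\'enon maps, rotation domains and Herman rings}

\subsection{H\'enon maps}
We use the normalization of \cite{Kr}:
$$h_{\beta,c}(x,y)=\bigl(e^{i\pi\beta}(x^2+c)-e^{2\pi i\beta}y,\;x\bigr),\qquad \beta,c\in\C .$$
This automorphism of $\C^2$ has Jacobian $b=e^{2\pi i\beta}$. The maps $h_{\beta,c}$ and
$h_{\beta+1,c}$ are conjugate by $-\mathrm{id}$. The map is \emph{conservative} if $\beta\in\R$
and \emph{dissipative} if $\Im\beta>0$. It has real coefficients if $\beta\in i\R$ and $c\in\R$.
Its fixed points are the points $(t,t)$ with
\begin{equation}\label{eq:fix}
c=2t\cos(\pi\beta)-t^2,
\end{equation}
and the sum of their multipliers is $2te^{i\pi\beta}$. By a \emph{Fatou component} we mean a
component of the interior of the set of points with bounded forward orbit.

\subsection{Rotation domains}
Let $\Omega$ be an invariant Fatou component of a conservative map $h=h_{\beta,c}$. The closure of
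the iterates of $h|_\Omega$ is a compact abelian Lie group of dimension $1$ or $2$ \cite{BS}. One
calls $\Omega$ a rotation domain of rank $1$ or $2$ accordingly. It is \emph{exotic} if it has rank
$2$ and contains no fixed point.

\begin{theo}[\cite{BBD}; see also \cite{Be}]\label{th:BBD}
If $\Omega$ has rank $2$, there is a biholomorphism from $\Omega$ onto a pseudoconvex Reinhardt
domain that conjugates $h$ to $\diag(\lambda_1,\lambda_2)$, where $\lambda_1,\lambda_2$ have
modulus $1$ and are multiplicatively independent.
\end{theo}

\subsection{Herman rings}
In the dissipative case we use the following classification.

\begin{theo}[\cite{BS,FS}]\label{th:BS}
Let $F$ be an iterate of a dissipative H\'enon map. Let $\Omega$ be an $F$-invariant Fatou
component containing a recurrent point that is not periodic. Then all $F$-orbits in $\Omega$
converge to a closed invariant Riemann surface $\Sigma\subset\Omega$. This surface is a disk or an
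annulus, and $F|_\Sigma$ is conjugate to an irrational rotation.
\end{theo}

When $\Sigma$ is an annulus it is called an \emph{attracting Herman ring}. It is \emph{invariant}
if one can take $F=h_{\beta,c}$.

\subsection{Earlier work}
Bedford \cite{Be} asked whether exotic rotation domains exist, and Ushiki \cite{U1} observed them
numerically. Krikorian \cite{Kr} proved that they exist for a positive measure set of real
parameters $(\beta,c)$ with $\beta$ near $1/3$. He also obtained the first Herman rings for H\'enon
maps, again for certain $\beta$ near $1/3$. His proof rests on a periodic orbit of a model vector
field, whose existence is verified by computer. He asks which other resonances produce these
objects, and whether a real H\'enon map can have a Herman ring.

According to Ushiki \cite{U2}, X.~Buff has found Herman rings for real parameters. We know of no
written account of that construction, and we claim no priority for the mere existence of real
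examples. Herman rings in other two-dimensional settings are constructed in \cite{Ya,GY,Cao}.

\section{Results}

\subsection{Exotic rotation domains}
An irrational number $\beta$ is a \emph{Brjuno number} if
$$\sum_{j\ge0}2^{-j}\log\Bigl(1\Big/\min_{1\le l\le 2^j}|e^{2\pi il\beta}-1|\Bigr)<\infty .$$
All Diophantine numbers, hence almost all real numbers, have this property.

\begin{thmA}
For every Brjuno number $\beta$ there is a set $E_\beta\subset\R$ of positive Lebesgue measure such
that $h_{\beta,c}$ has an invariant exotic rotation domain for every $c\in E_\beta$.
\end{thmA}

\begin{thmAp}
If the Brjuno number $\beta$ is close enough to $0$, one can choose $E_\beta$ so that, in addition,
both fixed points of $h_{\beta,c}$ are saddles.
\end{thmAp}

\subsection{Herman rings}

\begin{thmB}
There is $\e_0>0$ with the following property. For every $\beta$ with $1-\e_0<|b|<1$ there is a set
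of $c\in\C$, of positive one-dimensional Hausdorff measure, for which $h_{\beta,c}$ has an
attracting Herman ring. The periods of these rings are bounded.

Moreover, there is a finite set of roots of unity, not containing $1$, such that the ring can be
taken invariant when $b$ lies outside a given neighborhood of this set and $|b|<1$ is close enough
to $1$.
\end{thmB}

\begin{thmC}
For every real $b<1$ close enough to $1$, the real H\'enon map
$$(x,y)\mapsto\bigl(\sqrt b\,(x^2+c)-by,\;x\bigr)$$
has an invariant attracting Herman ring for a positive Lebesgue measure set of $c\in\R$.
\end{thmC}

Theorems A and B replace the neighborhood of $1/3$ in \cite{Kr} by the whole circle, and the
Jacobian is prescribed in advance. In Theorem B no Jacobian in the annulus is excluded. Theorem
A$'$ is the counterpart near $\beta=0$ of the hyperbolic case of \cite{Kr}. We do not recover the
information given there on the fixed points for $\beta$ near $1/3$.

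\subsection{What remains open}
One would like to know all Jacobians $0<|b|<1$ for which Herman rings occur. In particular,
\cite{Kr} asks whether they occur in the moderately dissipative range $|b|<1/4$ of \cite{LP}. We
neither prove nor disprove this, and our $\e_0$ is not explicit. We also do not know whether the
Brjuno condition in Theorem A can be weakened.

\section{Sketch of the proof}

\subsection{Invariant annuli}
We look for a $1$-periodic holomorphic solution of
\begin{equation}\label{eq:inv}
h_{\beta,c}^n(K(\theta))=K(\theta+\alpha),\qquad \alpha\in\R .
\end{equation}
The numbers $\beta$ and $\alpha$ are fixed and only $c$ is adjusted, so the small divisors never
move. If $K$ has Fourier modes of both signs, it does not come from an invariant disk. It then
yields a Herman ring or an exotic rotation domain (Section \ref{sec:crit}).

In Section \ref{sec:kam} we turn approximate solutions into exact ones, with estimates that are
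uniform as $b^n$ crosses the unit circle or passes through $1$. The Newton step is the one
developed for conformally symplectic maps by Calleja, Celletti and de la Llave \cite{CCL1}, who also
combine it with Lindstedt series near the conservative limit \cite{CCL2}. Here the area enclosed by
the curve is treated as a second error term. It must vanish if $b^n\ne1$. By compactness it is then
enough to build approximate solutions at each real $\beta_0$.

\subsection{Approximate solutions}
There are three constructions.
\begin{enumerate}
\item For all but finitely many $\beta_0$, annuli $\{z^kw=\mathrm{const}\}$ bifurcate from a fixed
point whose multipliers satisfy $\lambda_1^k\lambda_2=1$, with $k=2$ or $3$ (Section
\ref{sec:res}). Germs with such a relation are the one-resonant germs of \cite{BZ}.
\item For $\beta_0=0$ we approximate the map by a flow, an idea that is central in \cite{Kr}. Our
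flow is integrated by the Weierstrass function, and its closed orbits enclosing zero area
correspond to critical points of the Eisenstein series $E_4$ (Section \ref{sec:zero}).
\item For the remaining rational $\beta_0$ we use a pendulum in an island chain, and a critical
point of a theta function (Section \ref{sec:roots}).
\end{enumerate}

\section{Notations and preliminaries}

Let $\T_s=\{\theta\in\C/\Z:|\Im\theta|<s\}$, let $\|\cdot\|_s$ be the supremum norm on $\T_s$, and
put $\av g=\int_0^1g\,d\theta$. When $\alpha$ is given, $g_+=g(\cdot+\alpha)$. A map
$K:\T_s\to\C^2$ is \emph{two-sided} if it has nonzero Fourier coefficients of both positive and
negative index. Its \emph{action} is
$$\cA(K)=\tfrac12\av{\det(K,K')}.$$
By Stokes' formula, $\cA(G\circ K)=J\cA(K)$ if $G$ is holomorphic with constant Jacobian $J$ on a
ball containing the curve.

Fix $n\ge1$ and $|\beta|\le2$, and put $F_c=h^n_{\beta,c}$ and $B=b^n$. Let $\Lambda\ge3$. We write
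$x\prec y$ if $x\le\Lambda^Cy$ with $C$ depending only on $n$. Replacing $\Lambda$ by a fixed power
does not change this relation. Since $F_c(x,y)$ is a polynomial in $(c,x,y)$, it is $\prec1$,
together with its derivatives, when $|c|,|x|,|y|\prec1$.

A real number $\alpha$ is \emph{$\Lambda$-Diophantine} if
$$|e^{2\pi ik\alpha}-\zeta|\ge\Lambda^{-1}k^{-2}\qquad(k\in\Z\smallsetminus\{0\},\ \zeta\in\{1,B\}).$$
Then $\zeta u-u_+=-(g-\av g)$ has a unique solution $u=R_\zeta g$ of mean zero, and Fourier series
give
\begin{equation}\label{eq:coh}
\|R_\zeta g\|_{s-\delta}\le C\Lambda\delta^{-3}\|g\|_s\qquad(0<\delta<s\le1).
\end{equation}

Let $\sigma(x,y)=(\bar y,\bar x)$ and $\kappa(x,y)=(\bar x,\bar y)$. Then
$\sigma h_{\beta,c}\sigma=h_{\beta,\bar c}^{-1}$ if $\beta\in\R$, and
$\kappa h_{\beta,c}\kappa=h_{\beta,\bar c}$ if $\beta\in i\R$. So if $K$ solves \eqref{eq:inv}, then
in these two cases respectively
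$$K^\sigma(\theta)=\sigma K(-\bar\theta),\qquad K^\kappa(\theta)=\kappa K(\bar\theta)$$
solve \eqref{eq:inv} with $\bar c$ in place of $c$. Both operations preserve the vanishing of the
action.

\section{The invariant annulus theorem}\label{sec:kam}

\subsection{The linearized equation}
Let $\Lambda^{-1}\le s\le1$. A \emph{$\Lambda$-frame} on $\T_s$ is a triple $(K,c,Z)$, with
$K,Z:\T_s\to\C^2$ holomorphic, such that
$$\det(K',Z)=1,\qquad |c|,\ \|K\|_s,\ \|K'\|_s,\ \|Z\|_s\le\Lambda .$$
Let $\alpha$ be $\Lambda$-Diophantine. Put $E=F_c\circ K-K_+$. The \emph{error} of the frame is
$\e=\|E\|_s+|\cA(K)|$, and the frame is \emph{exact} if $\e=0$. Write
$$E=e_1K'_++e_2Z_+,\qquad V:=(\pa_cF_c)\circ K=v_1K'_++v_2Z_+ .$$
Let $S=\det(DF_c(K)Z,Z_+)$. Since $\det DF_c=B$,
\begin{equation}\label{eq:red}
\begin{aligned}
DF_c(K)K'&=K'_++E',\\
DF_c(K)Z&=SK'_++\bigl(B-\det(E',DF_c(K)Z)\bigr)Z_+ .
\end{aligned}
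\end{equation}
For $\Delta=\xi K'+\eta Z$ and $\dot c,\dot\alpha\in\C$ define
$$\cL(\Delta,\dot c,\dot\alpha)=DF_c(K)\Delta-\Delta_++\dot cV-\dot\alpha K'_+ .$$
By \eqref{eq:red}, up to a term of size $\prec|E'||\Delta|$,
\begin{equation}\label{eq:L}
\cL=(\xi-\xi_++S\eta+\dot cv_1-\dot\alpha)K'_++(B\eta-\eta_++\dot cv_2)Z_+ .
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:act}
\cA(K+\Delta)=\cA(K)-\av\eta+\cA(\Delta).
\end{equation}
Expanding the identity $\cA(K_++E)=\cA(F_c\circ K)=B\cA(K)$, and differentiating its second
equality in $c$, we get
\begin{equation}\label{eq:means}
\av{e_2}=(1-B)\cA(K)+\cA(E),\qquad \av{v_2}=\av{\det(V,E')}.
\end{equation}
Finally put $\Theta=\av{v_1+S\,R_Bv_2}$, so that $|\Theta|\prec1$.

\begin{lemma}\label{lem:lin}
Let $r=\|\cL(\Delta,\dot c,\dot\alpha)\|_s+|\av\eta|+\e\|\Delta\|_s$. Then
$|\dot\alpha-\Theta\dot c|\prec r$. If $\av\xi=0$, then also
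$\|\Delta\|_{s/2}\prec|\dot c|+|\dot\alpha|+r$.
\end{lemma}

\begin{proof}
The second component of \eqref{eq:L}, together with \eqref{eq:coh}, gives
$\|\eta-\dot cR_Bv_2\|_{3s/4}\prec r$. Insert this in the first component. Its mean gives the first
claim, and its nonzero Fourier modes give the second.
\end{proof}

\subsection{Existence and local uniqueness}

\begin{theo}\label{th:kam}
There is $C_0=C_0(n)$ such that the following holds. Let $\alpha$ be $\Lambda$-Diophantine, and let
$(K,c,Z)$ be a $\Lambda$-frame on $\T_s$ with $|\Theta|\ge\Lambda^{-1}$ and $\e\le\Lambda^{-C_0}$.
Then there is an exact $2\Lambda$-frame $(K_*,c_*,Z_*)$ on $\T_{s/2}$ with
$$|\Theta_*|\ge(2\Lambda)^{-1},\qquad \|K_*-K\|_{s/2}+|c_*-c|\prec\e .$$
\end{theo}

\begin{proof}
Define
\begin{align*}
\dot c&=-\Theta^{-1}\av{e_1+S(\cA(K)+R_Be_2)},\\
\eta&=\cA(K)+R_Be_2+\dot c\,R_Bv_2,\\
\xi&=R_1(e_1+S\eta+\dot cv_1).
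\end{align*}
The choice of $\dot c$ makes the argument of $R_1$ have mean zero. For $0<\delta\le s/4$ we have
$$|\dot c|+\|\Delta\|_{s-\delta}+\|\Delta'\|_{s-\delta}\le(\Lambda/\delta)^C\e .$$
By \eqref{eq:L} and \eqref{eq:means}, up to a term of size $\prec|E'||\Delta|$,
$$E+\cL(\Delta,\dot c,0)=\bigl(\cA(E)+\dot c\av{\det(V,E')}\bigr)Z_+ .$$
By \eqref{eq:act}, $\cA(K+\Delta)=\cA(\Delta)$. Taylor's formula now shows that the frame
$$\bigl(K+\Delta,\ c+\dot c,\ Z/(1+\det(\Delta',Z))\bigr)$$
has error at most $(\Lambda/\delta)^C\e^2$ on $\T_{s-\delta}$, provided $(\Lambda/\delta)^C\e\le1$.
The quantities $K,K',c,Z,\Theta$ have changed by at most $(\Lambda/\delta)^C\e$. No division by
$1-B$ has occurred.

Iterate with $\delta_j=2^{-j-2}s$. As long as the frames are $2\Lambda$-frames with
$|\Theta|\ge(2\Lambda)^{-1}$, their errors satisfy $\e_{j+1}\le(2^j\Lambda)^C\e_j^2$. For large
$C_0$ the $\e_j$ decay doubly exponentially and the sum of all the changes is $\prec\e$. Hence the
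bounds persist, and the frames converge on $\T_{s/2}$.
\end{proof}

\begin{lemma}\label{lem:uniq}
Let $\alpha$ be $\Lambda$-Diophantine, and let $(K,c,Z)$ be an exact $\Lambda$-frame on $\T_s$ with
$|\Theta|\ge\Lambda^{-1}$. Let $(\tilde K,\tilde c,\tilde\alpha)$ be another solution of
\eqref{eq:inv}, with $\cA(\tilde K)=0$ and
$$\|\tilde K-K\|_s+|\tilde c-c|+|\tilde\alpha-\alpha|\le\rho:=\Lambda^{-C_1}.$$
If $C_1=C_1(n)$ is large enough, then
$|\tilde\alpha-\alpha|\prec|\tilde c-c|\prec|\tilde\alpha-\alpha|$.
\end{lemma}

\begin{proof}
Consider $t\mapsto\av{\det(\tilde K(\cdot+t)-K,Z)}$ on $|t|<s/4$. Its value at $0$ is $\prec\rho$,
its derivative at $0$ differs from $1$ by $\prec\rho$, and its second derivative is $\prec1$ near
$0$. So it has a zero with $|t|\prec\rho$. After translating $\tilde K$ by this $t$, the difference
$\Delta=\tilde K-K$ satisfies $\av\xi=0$ and $\|\Delta\|_{3s/4}\prec\rho$.

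Put $\dot c=\tilde c-c$ and $\dot\alpha=\tilde\alpha-\alpha$. By \eqref{eq:act},
$\av\eta=\cA(\Delta)$. Subtracting the two invariance equations gives
$$\|\cL(\Delta,\dot c,\dot\alpha)\|_{s/2}+|\av\eta|
\prec\|\Delta\|_{s/2}^2+\rho(|\dot c|+|\dot\alpha|).$$
By the three circles theorem,
$\|\Delta\|_{s/2}^2\le\|\Delta\|_{s/4}\|\Delta\|_{3s/4}\prec\rho\|\Delta\|_{s/4}$. Lemma
\ref{lem:lin} on $\T_{s/2}$ therefore gives first $\|\Delta\|_{s/4}\prec|\dot c|+|\dot\alpha|$, and
then $|\dot\alpha-\Theta\dot c|\prec\rho(|\dot c|+|\dot\alpha|)$. Since
$\Lambda^{-1}\le|\Theta|\prec1$, the claim follows.
\end{proof}

\subsection{Approximate families}
The condition on $\Theta$ is automatic when the approximate solutions come in a family.

\begin{defin}
Let $\beta_0\in[0,1]$. An \emph{approximate family} for $h^n_{\beta_0,\cdot}$, of order $N$ and size
$\Lambda$, is a family $(K_\alpha,c_\alpha,Z_\alpha)$ of $\Lambda$-frames on $\T_{2/\Lambda}$ with
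the following properties. It depends holomorphically on $\alpha\in\bD(\alpha_1,\Lambda^{-1})$, for
some real $\alpha_1$. It satisfies
$$\|h^n_{\beta_0,c_\alpha}\circ K_\alpha-K_\alpha(\cdot+\alpha)\|_{1/\Lambda}+|\cA(K_\alpha)|
\le\Lambda^{-N}.$$
Each $K_\alpha$ has Fourier coefficients of norm at least $\Lambda^{-1}$, one of positive and one of
negative index.

The family is \emph{$\sigma$-symmetric} if, for real $\alpha$, $c_\alpha$ is real and
$K_\alpha^\sigma$ is a real translate of $K_\alpha$. We define \emph{$\kappa$-symmetric} in the same
way.
\end{defin}

\begin{prop}\label{prop:fam}
For each $n$ there is $N=N(n)\ge2$ with the following property. Suppose that $h^n_{\beta_0,\cdot}$
has an approximate family of order $N$ and size $\Lambda$, and let $|\beta-\beta_0|\le\Lambda^{-N}$.
Then there are a set $G\subset\R\smallsetminus\Q$ of positive measure and a bi-Lipschitz map
$c:G\to\C$, with $|c(\alpha)-c_\alpha|\le\Lambda^{-N/2}$, such that $h^n_{\beta,c(\alpha)}$ has a
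two-sided exact frame of frequency $\alpha$ for every $\alpha\in G$.

The map $c$ is real valued if the family is $\sigma$-symmetric and $\beta\in\R$, or
$\kappa$-symmetric and $\beta\in i\R$.
\end{prop}

\begin{proof}
Let $J$ be the real interval of length $\Lambda^{-1}$ centered at $\alpha_1$. For $\zeta\in\C$ and
$k\neq0$, the set of $\alpha\in J$ with $|e^{2\pi ik\alpha}-\zeta|<\Lambda^{-3}k^{-2}$ has measure at
most $\Lambda^{-3}k^{-2}$. So the $\Lambda^3$-Diophantine numbers fill $J$ up to measure
$7\Lambda^{-3}<|J|$. Let $G$ be a positive measure set of such numbers, of diameter at most
$\Lambda^{-N/2}$.

With $\beta$ in place of $\beta_0$, the errors on $\T_{1/\Lambda}$ are still $\prec\Lambda^{-N}$. Let
$\alpha\in G$ and $\Delta=\pa_\alpha K_\alpha$. Then
$$\cL(\Delta,\pa_\alpha c_\alpha,1)=\pa_\alpha E,\qquad \av\eta=-\pa_\alpha\cA(K_\alpha),$$
and both are $\prec\Lambda^{-N}$ by Cauchy's estimate in $\alpha$. For large $N$, Lemma
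\ref{lem:lin} gives $|1-\Theta\,\pa_\alpha c_\alpha|\le1/2$. Since
$|\pa_\alpha c_\alpha|\le2\Lambda^2$, we get $|\Theta|\ge\Lambda^{-4}$.

Theorem \ref{th:kam}, applied with $\Lambda^4$, gives an exact frame $(K,c(\alpha),Z)$ with
$(K,c(\alpha))$ within $\Lambda^{-N/2}$ of $(K_\alpha,c_\alpha)$. It is two-sided. Any two of these
solutions are at distance $\prec\Lambda^{-N/2}$, so $c$ is bi-Lipschitz by Lemma \ref{lem:uniq}.

In the symmetric cases, a real translate of $K^\sigma$ or $K^\kappa$ is an equally close solution,
with the same $\alpha$ and with parameter $\overline{c(\alpha)}$. Lemma \ref{lem:uniq} gives
$\overline{c(\alpha)}=c(\alpha)$.
\end{proof}

\section{From invariant annuli to Fatou components}\label{sec:crit}

In this section $(K,c,Z)$ is an exact frame for $F=h^n_{\beta,c}$, with irrational frequency
$\alpha$. We assume one of the following.
\begin{itemize}
\item[(D)] $|B|<1$.
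\item[(C)] $n=1$, $\beta$ is a Brjuno number, and for some $\gamma>0$ one has
$|e^{2\pi ik\alpha}b^l-1|\ge\gamma k^{-2}l^{-2}$ for all $k\ne0$ and $l\ge1$.
\end{itemize}
For fixed $\beta$, the inequality in (C) holds for almost every $\alpha$, by the usual summation of
measures. In both cases there are $\omega_j\in(0,1]$ with $\sum2^{-j}\log(1/\omega_j)<\infty$ and
\begin{equation}\label{eq:div}
|e^{2\pi ik\alpha}B^l-1|\ge\omega_j(1+|k|)^{-2}\qquad(k\in\Z,\ 1\le l\le2^{j+1}).
\end{equation}

\subsection{Linearization}
Let $R(\theta,u)=(\theta+\alpha,Bu)$. The next proof is Brjuno's scheme \cite{Br}, in which the order
of the error doubles at each step.

\begin{prop}\label{prop:linz}
There is a bounded local biholomorphism $\Psi:\T_{s'}\times\bD(0,\rho)\to\C^2$, for some
$s',\rho>0$, with $\Psi(\cdot,0)=K$ and $F\circ\Psi=\Psi\circ R$.
\end{prop}

\begin{proof}
By \eqref{eq:div} we can solve $S+g=Bg_+$. By \eqref{eq:red}, the map $\Psi_0=K+u(Z+gK')$ satisfies
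$F\circ\Psi_0-\Psi_0\circ R=O(u^2)$. Choose $s_0,\rho_0\le1$ and $M$ such that $\Psi_0$, $D\Psi_0$
and $(D\Psi_0)^{-1}$ are bounded by $M/2$ on $U_0=\T_{s_0}\times\bD(0,\rho_0)$.

Suppose that $\Psi_j$, $D\Psi_j$ and $(D\Psi_j)^{-1}$ are bounded by $M$ on
$U_j=\T_{s_j}\times\bD(0,\rho_j)$, and that
$$E_j:=F\circ\Psi_j-\Psi_j\circ R=O(u^m),\qquad m=2^j+1 .$$
Let $Y$ be the part of $(D\Psi_j\circ R)^{-1}E_j$ of orders $m,\dots,2m-2$ in $u$. Solve
$W\circ R-DR\cdot W=Y$ term by term. The divisors are those of \eqref{eq:div}, up to a factor $B$.
Put $\Psi_{j+1}=\Psi_j+D\Psi_j\cdot W$. Then
$$E_{j+1}=E_j-(D\Psi_j\circ R)Y+DE_j\cdot W+O(W^2)=O(u^{2m-1}).$$

Let $s_{j+1}=s_j-2^{-j-2}s_0$ and $\rho_{j+1}=\rho_je^{-2\delta_j}$, with $\delta_j\ge2^{-j}$. The
coefficient of $u^l$ in $Y$ is at most $C\rho_j^{-l}$. So on the domain of width
$(s_j+s_{j+1})/2$ and radius $\rho_je^{-\delta_j}$ we have
$|W|\le C^{j+1}\omega_j^{-1}e^{-m\delta_j}$. Cauchy's estimate gives
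$$\|\Psi_{j+1}-\Psi_j\|_{C^1(U_{j+1})}\le C^{j+1}(\omega_j\rho_j)^{-1}e^{-2^j\delta_j},$$
with $C$ independent of $j$. Take $\delta_j=2^{-j}\log\bigl(C_2^{j+1}/(\omega_j\rho_j)\bigr)$. The
right side becomes $(C/C_2)^{j+1}$, so for large $C_2$ the bounds by $M$ persist.

The numbers $x_j=\log(1/\rho_j)$ satisfy
$$x_{j+1}=(1+2^{1-j})x_j+2^{1-j}\log(C_2^{j+1}/\omega_j),$$
so they are bounded. Hence the $\Psi_j$ converge on a domain of positive width and radius. The error
of the limit vanishes to infinite order in $u$, so it is zero.
\end{proof}

\subsection{Excluding invariant disks}

\begin{prop}\label{prop:crit}
Assume that $K$ is two-sided. In case {\rm(D)}, $h_{\beta,c}$ has an attracting Herman ring whose
period divides $n$. In case {\rm(C)}, it has an invariant exotic rotation domain.
\end{prop}

\begin{proof}
The image of $\Psi$ is open, connected, bounded and forward invariant. So it lies in an
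$F$-invariant Fatou component $\Omega$. We use two remarks. A holomorphic function $g$ on $\T_{s'}$
with $g_+=\lambda g$ has the form $Ce^{2\pi ij\theta}$. And $K$ cannot have the form
$\psi(Ce^{2\pi ij\theta})$ with $\psi$ holomorphic on a disk centered at $0$, because it is
two-sided.

In case (D) the points $K(\theta)$ are recurrent and not periodic. They lie on the surface $\Sigma$
of Theorem \ref{th:BS}. If $\Sigma$ were a disk with linearizing parametrization $\psi$, the two
remarks applied to $g=\psi^{-1}\circ K$ would give a contradiction.

In case (C), the numbers $1,\alpha,\beta$ are rationally independent. For $u\neq0$ the orbit of
$\Psi(\theta,u)$ is dense in an immersed $2$-torus, so $\Omega$ has rank $2$. Suppose that $\Omega$
contains a fixed point. Then the Reinhardt domain of Theorem \ref{th:BBD} contains the origin.
Being pseudoconvex, it is complete. In its coordinates
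$K=(C_1e^{2\pi ij_1\theta},C_2e^{2\pi ij_2\theta})$. Since $\lambda_1,\lambda_2$ are multiplicatively
independent, $C_1C_2=0$. So $K$ bounds a coordinate disk, which contradicts the second remark.
\end{proof}

\section{The resonances $\lambda_1^2\lambda_2=1$ and $\lambda_1^3\lambda_2=1$}\label{sec:res}

\begin{prop}\label{prop:res}
Let $N\ge1$ and $M=8N$. If $\beta_0\in[0,1]$ is not a rational number with denominator at most $4M$,
then $h_{\beta_0,\cdot}$ has a $\sigma$-symmetric approximate family of order $N$.
\end{prop}

\subsection{Formal solutions}
Choose $k$ and a real $\alpha_0$ with $(k-1)\alpha_0+\beta_0\in\Z$ as follows. If
$\beta_0\in(\frac25,\frac35)$, take $k=3$ and $\frac15<|\alpha_0|<\frac14$. Otherwise take $k=2$ and
$\alpha_0=-\beta_0$. The numbers
$$[m]=\frac{\sin(\pi m\alpha_0)}{\sin(\pi\alpha_0)}$$
are nonzero for $0<|m|\le4M$.

Let $K(\theta)=(x(\theta),x(\theta-\alpha))$ with $x=t+\xi$, and let $c$ be given by \eqref{eq:fix}.
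Equation \eqref{eq:inv} with $n=1$ becomes $\cD\xi=\xi^2$. Here $\cD$ multiplies
$e^{2\pi il\theta}$ by $d_l(\alpha)-2t$, where $d_l(\alpha)=2\cos(2\pi l\alpha-\pi\beta_0)$. At
$\alpha=\alpha_0$ and $t=t_0:=d_1(\alpha_0)/2$, this factor is
\begin{equation}\label{eq:Dl}
D_l=\pm4\sin^2(\pi\alpha_0)\,[l-1][l+k],
\end{equation}
with a sign independent of $l$.

Give the monomial $z^iw^j$ the \emph{mode} $i-kj$, and let $\cD$ act on it accordingly. Put
$u=z^kw$. The monomials of mode $1$ are the $zu^j$, and those of mode $-k$ are the $wu^j$. Let
$$\xi=z+w+\sum_{2\le i+j\le M}\xi_{ij}z^iw^j ,$$
where $\xi_{ij}=0$ if the mode is $1$ or $-k$. Determine the other coefficients recursively from the
$z^iw^j$ term of $\cD\xi=\xi^2$. By \eqref{eq:Dl} they are holomorphic in $(\alpha,t)$ near
$(\alpha_0,t_0)$, and they are real for real $(\alpha,t)$. Modulo terms of degree greater than $M$,
\begin{equation}\label{eq:LS}
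\cD\xi-\xi^2=z\bigl(d_1-2t-P(u)\bigr)+w\bigl(d_{-k}-2t-Q(u)\bigr),
\end{equation}
where $P$ and $Q$ are polynomials vanishing at $0$.

\begin{lemma}\label{lem:PQ}
At $(\alpha_0,t_0)$ one has $P'(0)\ne Q'(0)$.
\end{lemma}

\begin{proof}
We first show that $Q'(0)=\frac{k+1}2P'(0)$. Let $\{g\}$ be the part of mode $1-k$ of a polynomial
$g$. Since $D_l=D_{1-k-l}$, we have $\{g\,\cD\tilde g\}=\{\tilde g\,\cD g\}$. Put
$\mathcal S=\{\frac12\xi\cD\xi-\frac13\xi^3\}$. By \eqref{eq:LS}, modulo terms of degree greater than
$M+1$,
$$z\pa_z\mathcal S=\{z\pa_z\xi\,(\cD\xi-\xi^2)\}=-zwQ(u),\qquad w\pa_w\mathcal S=-zwP(u).$$
Comparing the coefficients of $z^{k+1}w^2$ gives the relation.

It remains to show that $P'(0)$, the coefficient of $z^{k+1}w$ in $\xi^2$, is nonzero. After a
rescaling we may take $D_l=[l-1][l+k]$.

\emph{Case $k=2$.} We find
$$\xi_{20}=\frac1{[4]},\quad\xi_{30}=\frac{2\xi_{20}}{[2][5]},\quad\xi_{11}=-\frac2{[2]},\quad
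\xi_{21}=-\frac{2(\xi_{11}+\xi_{20})}{[2]}.$$
Put $\chi=2\cos2\pi\beta_0$. Then $[4]=\chi[2]$ and $[5]=\chi^2+\chi-1$, so
$$\tfrac12P'(0)=\xi_{30}+\xi_{20}\xi_{11}+\xi_{21}=\frac{2(2\chi^3-4\chi+3)}{[2][4][5]} .$$
Here $\chi\ge\chi_0:=-(1+\sqrt5)/2$. On $[\chi_0,0]$ the cubic is concave, with values $1$ and $3$
at the endpoints. On $[0,2]$ its minimum is $3-\frac83\sqrt{2/3}>0$. So it does not vanish.

\emph{Case $k=3$.} We find
\begin{gather*}
\xi_{20}=\frac1{[5]},\quad\xi_{30}=\frac{2\xi_{20}}{[2][6]},\quad
\xi_{40}=\frac{2\xi_{30}+\xi_{20}^2}{[3][7]},\quad\xi_{11}=-\frac2{[3]},\\
\xi_{21}=-\frac{2(\xi_{11}+\xi_{20})}{[2]^2},\quad
\xi_{31}=\xi_{11}(\xi_{21}+\xi_{20}\xi_{11}+\xi_{30}).
\end{gather*}
Hence
\begin{align*}
\tfrac12P'(0)&=\xi_{40}+\xi_{30}\xi_{11}+\xi_{20}\xi_{21}+\xi_{31}\\
&=\xi_{40}+2\xi_{30}\xi_{11}+\xi_{20}\xi_{11}^2-\frac{2(\xi_{11}+\xi_{20})^2}{[2]^2}.
\end{align*}
As $\frac15<|\alpha_0|<\frac14$, the numbers $[2],[3]$ are positive and $[5],[6],[7]$ are negative.
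So $\xi_{30}>0$ and $\xi_{20},\xi_{40},\xi_{11}<0$. All four terms are negative.
\end{proof}

\subsection{Proof of Proposition \ref{prop:res}}
By Lemma \ref{lem:PQ} and the implicit function theorem, the equations
$$d_1-2t=P(u),\qquad d_{-k}-2t=Q(u)$$
have a holomorphic solution $(t(\alpha),u(\alpha))$ near $\alpha_0$, with value $(t_0,0)$ at
$\alpha_0$. It is real for real $\alpha$. The function
$$d_1-d_{-k}=4\sin\bigl(\pi((k-1)\alpha+\beta_0)\bigr)\sin\bigl(\pi(k+1)\alpha\bigr)$$
has a simple zero at $\alpha_0$, and so does $u$.

Let $\e>0$ be small and $r=\e^{1/(k+1)}$. For $|\alpha-\alpha_0-\e|<\e/2$ substitute
$$z=re^{2\pi i\theta},\qquad w=u(\alpha)r^{-k}e^{-2\pi ik\theta}.$$
On $\T_1$ both $|z|$ and $|w|$ are comparable to $r$. This defines $K_\alpha$ and $c_\alpha$. By
\eqref{eq:LS}, $E=O(r^{M+1})$. By the first identity in \eqref{eq:means}, and because
$e^{2\pi i\beta_0}\ne1$, the action is also $O(r^{M+1})$.

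The Fourier coefficients of $x$ of index $1$ and $-k$ are $r$ and $u(\alpha)r^{-k}$. With
$Z^0=z^{-1}(1,e^{2\pi ik\alpha})$ we have
$$\det(K_\alpha',Z^0)=2\pi i(e^{2\pi ik\alpha}-e^{-2\pi i\alpha})+O(r),$$
which stays away from $0$. Put $Z_\alpha=Z^0/\det(K'_\alpha,Z^0)$. For small $\e$ we obtain an
approximate family of order $N$ and size $\Lambda=\e^{-2}$.

For real $\alpha$, the number $c_\alpha$ and the Fourier coefficients of $x$ are real. Hence
$K_\alpha^\sigma=K_\alpha(\cdot+\alpha)$. \qed

\section{Closed orbits of zero action and the case $\beta_0=0$}\label{sec:zero}

\subsection{Persistence}
For a function $H(X,Y)$ let $\mathcal X_H=(\pa_YH,-\pa_XH)$, and let $\phi^t_H$ be its flow. A
\emph{closed orbit} of frequency $\omega\in\C^*$ is a nonconstant holomorphic map
$\Gamma:\T_s\to\C^2$ with $\omega\Gamma'=\mathcal X_H\circ\Gamma$.

\begin{lemma}\label{lem:ham}
Let $H_\e$ be a family of entire functions, holomorphic in $\e$ near $0$. Let $\Gamma_0$ be a closed
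orbit of $H_0$ of zero action, and fix a line transverse to it at $\Gamma_0(0)$. For small $\e$ there
is a unique nearby closed orbit $\Gamma_\e$ of $H_\e$ that has zero action and starts on this line.
The orbit and its frequency $\omega(\e)$ are holomorphic in $\e$. On a fixed strip there is also a
holomorphic family $Z_\e$ with $\det(\Gamma'_\e,Z_\e)=1$.
\end{lemma}

\begin{proof}
Parametrize the line near $\Gamma_0(0)$ by the energy $\mathcal E$. A trajectory starting on it
returns to it at a complex time $T(\mathcal E,\e)$ close to $1/\omega(0)$. It returns with the same
energy, so it is closed. For these orbits
$$\pa_{\mathcal E}\cA(\Gamma)=T\av{\det(\pa_{\mathcal E}\Gamma,\mathcal X_H\circ\Gamma)}=-T\ne0,$$
and the implicit function theorem applies. As $\Gamma_0'$ has no zero, the Bezout identity for
holomorphic functions on $\T_s$ gives $Z_0$. Put $Z_\e=Z_0/\det(\Gamma'_\e,Z_0)$.
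\end{proof}

Let $\wp$ be the Weierstrass function of $\Z+\tau\Z$, with $\Im\tau>0$, and let $q=e^{2\pi i\tau}$. We
shall use the classical expansion
\begin{equation}\label{eq:wp}
\wp(\theta+\tau/2)=\mathrm{const}-8\pi^2\sum_{l\ge1}\frac{l\,q^{l/2}}{1-q^l}\cos2\pi l\theta
\qquad(|\Im\theta|<\Im\tau/2).
\end{equation}

\subsection{The parabolic fixed point}

\begin{prop}\label{prop:zero}
For every $N$, $h_{0,\cdot}$ has an approximate family of order $N$ that is both
$\sigma$-symmetric and $\kappa$-symmetric. If $\Lambda$ is its size, then $c_\alpha>1+\Lambda^{-1}$
for real $\alpha$.
\end{prop}

\begin{proof}
\emph{The model orbit.} By \eqref{eq:wp},
$$\av{\wp'(\cdot+\tau/2)^2}=128\pi^6\sum_{l\ge1}\frac{l^4q^l}{(1-q^l)^2}
=\frac{8\pi^6}{15}\,q\frac{dE_4}{dq},$$
where $E_4=1+240\sum l^3q^l/(1-q^l)$. On the line $\Re\tau=1/2$ the function $E_4$ is real. It
vanishes at $\Im\tau=\sqrt3/2$ and at the equivalent point $\Im\tau=1/(2\sqrt3)$. The first zero is
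simple and $E_4>0$ above it, so $E_4$ has a negative minimum between the two. Fix $\tau$ at this
minimum. (Such critical points are well known; see \cite{SS,GO}.)

Then $g_2=\frac43\pi^4E_4<0$. Put $\gamma=-3g_2>0$. Since $\wp''=6\wp^2-g_2/2$, the curve
$$\Gamma_0(\theta)=(6\wp,6\wp')(\theta+\tau/2)$$
is a closed orbit of frequency $1$ of $H_0=Y^2/2-X^3/3-\gamma X$. Its action is $-36\av{\wp'^2}=0$.
It crosses $\{Y=0\}$ transversally at $\theta=0$. With $\iota(X,Y)=(X,-Y)$, it satisfies
\begin{equation}\label{eq:sym}
\iota\Gamma(-\theta)=\Gamma(\theta),\qquad \overline{\Gamma(\bar\theta)}=\Gamma(\theta+\tfrac12).
\end{equation}
The second identity holds because $\bar\tau=1-\tau$.

\emph{Approximation by a flow.} Put $c=1+\gamma\e^4$, $(x+y)/2=1+\e^2X$ and $x-y=\e^3Y$. Then
$h_{0,c}$ becomes the map $G_\e:(X,Y)\mapsto(X_1,Y_1)$, where
$$Y_1=Y+\e\bigl((X+\e Y/2)^2+\gamma\bigr),\qquad X_1=X+\e(Y+Y_1)/2 .$$
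Thus $G_\e=\mathrm{id}+\e\mathcal X_{H_0}+O(\e^2)$. It is real, preserves area, and is reversed by
$\iota$. Its formal logarithm is a power series in $\e$ whose coefficients are polynomial vector
fields. By uniqueness of the logarithm, these fields are real, divergence free, and reversed by
$\iota$. Truncating, we get for any $M$ a real polynomial $H_\e=H_0+O(\e)$, even in $Y$, such that
$G_\e=\phi^\e_{H_\e}+O(\e^M)$ on compact sets.

Apply Lemma \ref{lem:ham} with the line $\{Y=0\}$. Then
$$G_\e\circ\Gamma_\e=\Gamma_\e(\cdot+\alpha)+O(\e^M),\qquad \alpha=\e\omega(\e).$$
The orbit $\iota\Gamma_\e(-\theta)$ has the same initial point and frequency as $\Gamma_\e$, so the
two are equal. In particular $\Gamma_\e(\frac12)\in\{Y=0\}$. For real $\e$, uniqueness then shows
that the orbit $\overline{\Gamma_\e(\bar\theta+\frac12)}$ equals $\Gamma_\e$. Thus $\omega(\e)$ is
real and $\Gamma_\e$ satisfies \eqref{eq:sym}.

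Now express $\e$ as a function of $\alpha$, and let $K_\alpha$ be $\Gamma_\e$ in the coordinates
$(x,y)$. Transport $Z_\e$ as well, and divide it by the Jacobian of the change of coordinates. The
result has size $O(\e^{-3})$. By \eqref{eq:wp}, the Fourier coefficients of $K_\alpha$ of index
$\pm1$ are comparable to $\e^2$. Take $M>5N$ and a small $\alpha_1>0$. We obtain an approximate
family of order $N$ and size $\Lambda=\alpha_1^{-5}$, with $c_\alpha=1+\gamma\e^4>1+\Lambda^{-1}$ for
real $\alpha$. The involution $\iota$ corresponds to $(x,y)\mapsto(y,x)$, so \eqref{eq:sym} gives both
symmetries.
\end{proof}

\section{The other roots of unity}\label{sec:roots}

\begin{prop}\label{prop:roots}
For every rational $\beta_0\in(0,1)$ there is $n\ge1$ such that $h^n_{\beta_0,\cdot}$ has approximate
families of every order.
\end{prop}

Let $p\geq2$ be the order of $b_0=e^{2\pi i\beta_0}$. For $\lambda\in\C^*$ put $\mu=b_0/\lambda$ and
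$t=e^{-i\pi\beta_0}(\lambda+\mu)/2$, and define $c$ by \eqref{eq:fix}. If $\lambda\ne\mu$, let
$f_\lambda$ be $h_{\beta_0,c}$ in the coordinates $(z,w)$ given by
$$(x,y)=(t,t)+z(\lambda,1)+w(\mu,1)/(\lambda-\mu).$$
Then $dx\wedge dy=dz\wedge dw$ and $Df_\lambda(0)=\diag(\lambda,\mu)$. Put $I=zw$.

\subsection{Normal forms}
If $\lambda$ is not a root of unity, a formal area preserving change of coordinates tangent to the
identity brings $f_\lambda$ to its unique Birkhoff normal form
$$\bigl(\lambda ze^{T(I)},\ \mu we^{-T(I)}\bigr),\qquad T=\sum_{j\ge1}T_j(\lambda)I^j .$$
Each $T_j$ results from finitely many divisions by numbers $\lambda^i\mu^l-b_0$, so it is a rational
function of $\lambda$.

Let $a>2$ satisfy $a\equiv2\bmod2p$, and put $n=pa$. Choose a primitive $n$-th root of unity
$\lambda_0$ with $\lambda_0^a=b_0$. Then $\mu_0=\lambda_0^{a-1}\neq\lambda_0$ is also a primitive
$n$-th root of unity with $\mu_0^a=b_0$. Let $L=\diag(\lambda_0,\mu_0)$.

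Call $z^iw^j$ \emph{resonant} if $\lambda_0^i\mu_0^j=b_0$. This forces $a\mid i-j$. The monomials $I$,
$z^a$ and $w^a$ are resonant. The flow of a Hamiltonian made of resonant monomials commutes with $L$.

Let $\lambda=\lambda_0e^\delta$ and $M\ge2a$. There are area preserving germs $\Phi_\delta$ tangent to
the identity, and a polynomial $H$ made of resonant monomials, both holomorphic in $\delta$ near $0$,
such that
\begin{equation}\label{eq:nf}
\Phi_\delta^{-1}\circ f_\lambda\circ\Phi_\delta=L\circ\phi^1_H+O(|(z,w)|^M).
\end{equation}
This is the usual resonant normal form (compare \cite{Ta} and \cite{Kr}), obtained by induction on
the degree. The lowest order discrepancy is a Hamiltonian field. A nonresonant monomial in its
Hamiltonian is removed by a conjugation, since $\lambda^i\mu^j\neq b_0$ for small $\delta$. A
resonant one is absorbed in $H$, after division by a factor close to $1$. We have
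$$H=g(I,\delta)+A(\delta)z^a+A^*(\delta)w^a+H^\flat,\qquad
g=\delta I+\sum_{j\ge2}g_j(\delta)I^j,$$
where $H^\flat$ consists of monomials $z^iw^j$ with $|i-j|\ge a$ and $i+j>a$.

\begin{lemma}\label{lem:A}
$A(0)A^*(0)\ne0$.
\end{lemma}

\begin{proof}
Suppose $A(0)=0$. At $\delta=0$ the field $\mathcal X_H$ is then $O(z^a)$ on $\{w=0\}$. So the curve
$\psi(z)=\Phi_0(z,0)$ satisfies $f_{\lambda_0}(\psi(z))=\psi(\lambda_0z)+O(z^a)$. Along it write
$e^{i\pi\beta_0}(x-t)=\sum\xi_lz^l$, and rescale $z$ so that $\xi_1=1$. For $2\le l\le a-1$ we get
$$D_l\xi_l=\sum_{i+j=l}\xi_i\xi_j,\qquad
D_l=\lambda_0^l+\lambda_0^{a-l}-\lambda_0-\lambda_0^{a-1}.$$
Since $D_{a-1}=0$, it follows that $\sum_{i+j=a-1}\xi_i\xi_j=0$.

These are identities in $\Q(\lambda_0)$, so we may replace $\lambda_0$ by its Galois conjugate
$e^{2\pi i/n}$. Then
$$D_l=2e^{i\pi/p}\Bigl(\cos\frac{\pi(2l-a)}n-\cos\frac{\pi(a-2)}n\Bigr)$$
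is a positive multiple of $e^{i\pi/p}$ for $1<l<a-1$. By induction $\xi_l$ is a positive multiple of
$e^{-i\pi(l-1)/p}$ for $l<a-1$. All terms of the last sum have the same argument, so the sum is not
zero. This is a contradiction. The same argument with $\mu_0$ in place of $\lambda_0$ applies to $A^*$.
\end{proof}

\begin{lemma}\label{lem:twist}
One can choose $a$, $\lambda_0$ and $m\ge1$ so that $a>2m+2$ and
$$g=\delta I+g_{m+1}(\delta)I^{m+1}+O(I^{m+2}),\qquad g_{m+1}(0)\neq0 .$$
\end{lemma}

\begin{proof}
Start with any $a$ and $\lambda_0$ as above. If $\lambda=\lambda_0e^\delta$ is not a root of unity,
further conjugations by flows of resonant Hamiltonians remove from $H$ all monomials with $i\ne j$.
This leaves a function $\tilde g(I)$ with $\tilde g'=\delta+T$, up to the order of truncation. The
removed monomials have degree at least $a$. They first contribute to $\tilde g$ through the Poisson
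bracket of $z^a$ and $w^a$, which gives
$$\tilde g=g-\frac{aAA^*}{\delta}I^{a-1}+O(I^a).$$
Therefore $T_j=(j+1)g_{j+1}(\delta)$ for $j<a-2$. By Lemma \ref{lem:A}, $T_{a-2}$ has a pole at
$\lambda_0$. In particular the $T_j$ are not all identically zero.

Let $m$ be the least index with $T_m\not\equiv0$. The rational function $T_m$ has finitely many
zeros, so $T_m(\lambda_0)\ne0$ when $a$ is large. Choose such an $a>2m+2$ and use again
$T_j=(j+1)g_{j+1}$ for $j\le m$.
\end{proof}

From now on $a$, $\lambda_0$, $m$ and $n=pa$ are fixed. They do not depend on $M$.

\subsection{The pendulum}

\begin{lemma}\label{lem:pend}
There are a constant $k\ne0$ and a nonconstant even holomorphic function $\varphi$ on some $\T_s$
such that $\varphi''=2k(e^\varphi-e^{-\varphi})$ and $\av{\varphi'^2}=0$.
\end{lemma}

\begin{proof}
Let $e_1=\wp(1/2)$. There is $k\ne0$ with $(\wp(\zeta)-e_1)(\wp(\zeta+\frac12)-e_1)=k^2$, and
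comparing poles gives
$$\bigl(\log(\wp-e_1)\bigr)''(\zeta)=2\wp(\zeta)-2\wp(\zeta+\tfrac12).$$
For $|\Im\theta|<\Im\tau/2$ put $\varphi(\theta)=\log\bigl((\wp(\theta+\tau/2)-e_1)/k\bigr)$. This
function is holomorphic, even, and solves the equation. It is $1$-periodic because
$\varphi(\theta)+\varphi(\theta+\frac12)$ is constant. By \eqref{eq:wp},
$$\av{\varphi'^2}=128\pi^2\sum_{l\text{ odd}}\frac{q^l}{(1-q^l)^2}
=-64\pi^2\,\frac{q\,\vartheta'(q)}{\vartheta(q)},$$
where, by Gauss' identity,
$$\vartheta(q)=\prod_{l\ge1}\frac{1-q^l}{1+q^l}=\sum_{j\in\Z}(-1)^jq^{j^2}.$$

It remains to find a zero of
$$f(q)=-\tfrac12\vartheta'(q)=1-4q^3+9q^8-16q^{15}+\cdots$$
in the unit disk. (This is a special case of a result of \cite{SS}; here is a direct argument.) On
$|q|\le0.9$ we have $|f|\le(1-0.9)^{-2}=100$. If $f$ had no zero, Carath\'eodory's inequality would
bound the coefficient of $q^{12}$ in $\log f$ by $2\log(100)/0.9^{12}<33$. But this coefficient is
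$-4^4/4=-64$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:roots}}
For small $\e\in\C$ define $\delta=\delta(\e)=O(\e^{2m})$ by $\pa_Ig(\e^2,\delta)=0$. Let
$\nu=a/2-m+1$, an integer with $3\le\nu\le a-\nu$. Introduce coordinates $(X,Y)$ by
$$z=\e e^X,\qquad I=\e^2+\e^\nu Y,\qquad w=I/z .$$
Then $dz\wedge dw=\e^\nu dX\wedge dY$. We have $\pa_I^jg(\e^2,\delta)=O(\e^{2(m+1-j)})$ for $j\ge2$,
and $H^\flat=O(\e^{a+1})$. Taylor's formula gives
$$H=g(\e^2,\delta)+\e^aH_\e(X,Y),\qquad
H_0=\frac\ell2Y^2+A(0)e^{aX}+A^*(0)e^{-aX},$$
where $H_\e$ is holomorphic in $\e$ and $\ell=m(m+1)g_{m+1}(0)\ne0$. In these coordinates the field
$\mathcal X_H$ is $\e^{a-\nu}\mathcal X_{H_\e}$.

By Lemma \ref{lem:A}, a translation of $aX$ and a complex rescaling of time turn the equations of
motion of $H_0$ into the equation of Lemma \ref{lem:pend}. So $H_0$ has a closed orbit
$\Gamma_0=(X_0,Y_0)$ with $X_0=\varphi/a+\mathrm{const}$ and $Y_0$ proportional to $\varphi'$. Its
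action is a multiple of $\av{\varphi'^2}=0$. Lemma \ref{lem:ham} gives $\Gamma_\e$, $\omega(\e)$ and
$Z_\e$.

Let $K$ be the image of $\Gamma_\e$ under $(X,Y)\mapsto(z,w)$, followed by $\Phi_\delta$ and by the
affine map to the coordinates $(x,y)$. The action of $K$ is zero. Since $L^n=\mathrm{id}$ and $L$
commutes with $\phi^1_H$, formula \eqref{eq:nf} gives
$$h^n_{\beta_0,c}\circ K=K(\cdot+\alpha)+O(\e^M),\qquad \alpha=n\e^{a-\nu}\omega(\e).$$
For small $\alpha_1>0$, this relation defines a holomorphic branch $\e(\alpha)$ on
$|\alpha-\alpha_1|<\alpha_1/2$, with $|\e|^{a-\nu}$ comparable to $\alpha_1$.

The image $Z$ of $\e^{-\nu}Z_\e$ satisfies $\det(K',Z)=1$ and $Z=O(\e^{-\nu})$. The $z$-coordinate of
$K$ is $\e(e^{X_0}+O(\e))$. As $e^{X_0}$ is even and nonconstant, $K$ has Fourier coefficients of
both signs that are comparable to $\e$. Given $N$, take $M>2Na$ and $\alpha_1$ small. We obtain an
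approximate family of order $N$ and size $\Lambda=\alpha_1^{-2}$. \qed

\section{Proofs of the main theorems}

\subsection{Proof of Theorems A and A$'$}
Let $\beta$ be a Brjuno number, which we may take in $(0,1)$. Apply Proposition \ref{prop:res} with
$\beta_0=\beta$ and $N=N(1)$, and then Proposition \ref{prop:fam}. We get a set $G$ of positive
measure and a bi-Lipschitz map $c:G\to\R$. Remove from $G$ the null set on which condition (C) fails.
By Proposition \ref{prop:crit}, $E_\beta=c(G)$ has the property stated in Theorem A.

For Theorem A$'$ use the family of Proposition \ref{prop:zero} instead, for Brjuno numbers with
$|\beta|\le\Lambda^{-N(1)}$. Then $c(\alpha)>1\ge\cos^2\pi\beta$, so the two roots $t$ of
\eqref{eq:fix} are not real. The multipliers at $(t,t)$ are $e^{i\pi\beta}\zeta^{\pm1}$ with
$\zeta+\zeta^{-1}=2t\notin\R$. Hence $|\zeta|\ne1$, and both fixed points are saddles. \qed

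\subsection{Proof of Theorem B}
Let $\cR\subset\R/\Z$ be the finite set of nonzero rational classes excluded in Proposition
\ref{prop:res} for $N=N(1)$. By Propositions \ref{prop:res}, \ref{prop:zero} and \ref{prop:roots},
every $\beta_0\in\R/\Z$ has an integer $n(\beta_0)$ and an approximate family for
$h_{\beta_0,\cdot}^{n(\beta_0)}$ of order $N(n(\beta_0))$. Moreover $n(\beta_0)=1$ for
$\beta_0\notin\cR$.

By Propositions \ref{prop:fam} and \ref{prop:crit}, there is an open disk centered at $\beta_0$ with
the following property. For every $\beta$ in it with $\Im\beta>0$, the map $h_{\beta,c}$ has an
attracting Herman ring, of period dividing $n(\beta_0)$, for all $c$ in a bi-Lipschitz image of a
positive measure subset of $\R$.

Finitely many of these disks cover $\R/\Z$, and hence a strip around it. This proves the first
assertion. For the second, cover the complement in $\R/\Z$ of a neighborhood of $\cR$ by finitely
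many disks with centers outside $\cR$. \qed

\subsection{Proof of Theorem C}
Apply Proposition \ref{prop:fam} to the $\kappa$-symmetric family of Proposition \ref{prop:zero},
with $\beta\in i\R$ and $0<\Im\beta\le\Lambda^{-N(1)}$. The corresponding Jacobians fill an interval
with right endpoint $1$. For each of them, $c(G)$ is a subset of $\R$ of positive measure.
Proposition \ref{prop:crit}, in case (D) with $n=1$, gives the invariant Herman ring. \qed

\begin{thebibliography}{CCL2}

\bibitem[BBD]{BBD} D.~Barrett, E.~Bedford, J.~Dadok, \emph{$\T^n$-actions on holomorphically
separable complex manifolds}, Math. Z. 202 (1989), 65--82.

\bibitem[Be]{Be} E.~Bedford, \emph{Fatou components for conservative holomorphic surface
automorphisms}, in: Geometric Complex Analysis, Springer Proc. Math. Stat. 246, 2018.

\bibitem[BS]{BS} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II. Stable
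manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem[BZ]{BZ} F.~Bracci, D.~Zaitsev, \emph{Dynamics of one-resonant biholomorphisms}, J. Eur.
Math. Soc. 15 (2013), 179--200.

\bibitem[Br]{Br} A.~D.~Brjuno, \emph{Analytic form of differential equations}, Trans. Moscow Math.
Soc. 25 (1971), 131--288.

\bibitem[CCL1]{CCL1} R.~Calleja, A.~Celletti, R.~de la Llave, \emph{A KAM theory for conformally
symplectic systems: efficient algorithms and their validation}, J. Differential Equations 255
(2013), 978--1049.

\bibitem[CCL2]{CCL2} R.~Calleja, A.~Celletti, R.~de la Llave, \emph{Domains of analyticity of
Lindstedt expansions of KAM tori in dissipative perturbations of Hamiltonian systems},
arXiv:1506.00057.

\bibitem[Cao]{Cao} J.~Cao, \emph{Dynamics on projective K3 surfaces: Herman rings},
arXiv:2609.38013.

\bibitem[FS]{FS} J.~E.~Forn{\ae}ss, N.~Sibony, \emph{Classification of recurrent domains for some
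holomorphic maps}, Math. Ann. 301 (1995), 813--820.

\bibitem[GY]{GY} N.~Goncharuk, M.~Yampolsky, \emph{Rotation domains for maps of bounded type},
arXiv:2605.20376.

\bibitem[GO]{GO} S.~Gun, J.~Oesterl\'e, \emph{Critical points of Eisenstein series}, Mathematika 68
(2022), 259--298.

\bibitem[Kr]{Kr} R.~Krikorian, \emph{Existence of Exotic rotation domains and Herman rings for
quadratic H\'enon maps}, arXiv:2511.01044.

\bibitem[LP]{LP} M.~Lyubich, H.~Peters, \emph{Classification of invariant Fatou components for
dissipative H\'enon maps}, Geom. Funct. Anal. 24 (2014), 887--915.

\bibitem[SS]{SS} H.~Saber, A.~Sebbar, \emph{On the critical points of modular forms}, J. Number
Theory 132 (2012), 1780--1787.

\bibitem[Ta]{Ta} F.~Takens, \emph{Forced oscillations and bifurcations}, Comm. Math. Inst.
Rijksuniv. Utrecht 3 (1974), 1--59.

\bibitem[U1]{U1} S.~Ushiki, \emph{Exotic rotation domains in complex H\'enon dynamics}, slides,
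March 2023.

\bibitem[U2]{U2} S.~Ushiki, \emph{Attracting Herman rings for H\'enon dynamics}, slides, Kyoto,
April 2024.

\bibitem[Ya]{Ya} M.~Yampolsky, \emph{KAM-renormalization and Herman rings for 2D maps}, C. R. Math.
Rep. Acad. Sci. Canada 43 (2021), 78--86.

\end{thebibliography}

\end{document}
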